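\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Mag}{{\mathsf M}}
\newcommand{\hG}{\hat\Gamma}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\LARGE\bf Fisher's Exponent for the Random Ising Chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{.3in}

\begin{abstract}
D.~S.~Fisher predicted that the critical behavior of the random
transverse-field Ising chain and of the McCoy--Wu model is governed by the
exponent $\theta=(3-\sqrt5)/2$. We prove this for bounded disorder of any
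strength. The mean critical correlation at distance $n$ is asymptotic to a
multiple of $n^{-\theta}$. The spontaneous magnetization vanishes with
exponent $\theta$. The magnetization in a small field is given by Fisher's
scaling function. The proof uses the dyadic strong approximation of
Koml\'os, Major, and Tusn\'ady to match the large excursions of a random
walk potential with those of a Brownian motion. The estimates relating the
spins to the potential are proved in the last section.
\end{abstract}

\section{Introduction}

McCoy and Wu \cite{MW} introduced an Ising model on $\Z^2$ whose couplings
are random but constant along each column. Its anisotropic limit is the
quantum Ising chain in a random transverse field. Fisher \cite{F1,F2}
studied these models by a nonrigorous renormalization procedure under which
the disorder grows without bound. He predicted that the bulk magnetization
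and the mean bulk correlations are governed by
\[ \theta=\frac{3-\sqrt5}{2}=0.3819\ldots . \]
He also found the scaling function of the magnetization in a longitudinal
field, where the model no longer reduces to free fermions. We prove these
predictions.

Fix $\kappa>0$. Let $(J_x,h_x)$, $x\in\Z$, be independent pairs with a
common law $\nu$ on $[\kappa,1-\kappa]^2$. For $0<\epsilon\le1$ and
$H\ge0$, consider the Ising model on $\Z^2$ with external field
$\epsilon H$, coupling $K_x$ between $(x,t)$ and $(x+1,t)$, and coupling
$K'_x$ between $(x,t)$ and $(x,t+1)$, where
\[ \tanh K_x=\epsilon J_x,\qquad e^{-2K'_x}=\epsilon h_x. \]
The case $\epsilon=1$ is the {\em McCoy--Wu model}, with both kinds of
coupling allowed to be random. We write $\sigma_x$ for the spin at $(x,0)$.
As $\epsilon\to0$, the transfer matrix of a strip is proportional to
$1-\epsilon{\cal H}+O(\epsilon^2)$, where, in terms of Pauli matrices,
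\[ {\cal H}=-\sum_xJ_x\sigma^{(3)}_x\sigma^{(3)}_{x+1}
   -\sum_xh_x\sigma^{(1)}_x-H\sum_x\sigma^{(3)}_x . \]
Hence the law of a row converges to the law of the $\sigma_x^{(3)}$ in the
ground state of ${\cal H}$. This is the {\em random transverse-field Ising
chain}, and we call it the case $\epsilon=0$.

Fix $\epsilon\in[0,1]$. Let $\av{\cdot}_H$ be the limit as $N\to\infty$ of
the state in the strip $|x|\le N$ with plus boundary conditions. We omit the
subscript when $H=0$. The symbols $\Prob,\E$ refer to the environment. Put
\[ v=\Var\log\frac{J_0}{h_0},\qquad
   \delta=\frac1v\,\E\log\frac{J_0}{h_0},\qquad
   \Mag(\nu,H)=\E\av{\sigma_0}_H . \]
We call $\nu$ {\em critical} if $v>0$ and $\delta=0$.

For $\gamma\in\R$, let $P_\gamma$ be the solution on $(0,\infty)$ of
\begin{equation}\label{ode}
 P''+4\gamma\coth(\gamma s)\,P'
 +\Big(\frac{2\gamma}{e^{2\gamma s}-1}\Big)^2P=0,
 \qquad \lim_{s\downarrow0}s^\theta P(s)=1.
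\end{equation}
For $\gamma=0$ the coefficients are $4/s$ and $1/s^2$. The exponents at the
regular singular point $0$ are $-(3\pm\sqrt5)/2$, so $P_\gamma$ exists and
is unique. Let $\Phi(\gamma)=P_\gamma(1)$. Then $\Phi(0)=1$ and
$P_\gamma(s)=s^{-\theta}\Phi(\gamma s)$.

\begin{theorem}\label{mag}
For every critical $\nu_0$ there is a $\mu\in(0,\infty)$ such that the
following holds as $\nu\to\nu_0$ weakly.
\begin{itemize}
\item[(a)] If $H\downarrow0$ and $\delta\log(1/H)\to\gamma\in\R$, then
\[ \Mag(\nu,H)\sim\mu\,\Phi(\gamma)\,[\log(1/H)]^{-\theta}. \]
\item[(b)] If $\delta>0$, then
\[ \Mag(\nu,0)\sim\mu\,\Phi_\infty\,\delta^\theta,\qquad
 \mbox{where }\ \Phi_\infty=\lim_{\gamma\to\infty}
 \gamma^{-\theta}\Phi(\gamma)\in(0,\infty). \]
\end{itemize}
\end{theorem}

\begin{theorem}\label{corr}
If $\nu$ is critical, then for every $p>0$ there is a $c_p\in(0,\infty)$
such that
\[ \E\big[\av{\sigma_0\sigma_n}^p\big]\sim c_p\,n^{-\theta},
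 \qquad n\to\infty. \]
\end{theorem}

\begin{remark}
In the McCoy--Wu model, $\E\log(J_0/h_0)$ has a positive derivative in the
inverse temperature. So (b) says that the spontaneous magnetization is
asymptotic to a multiple of $(T_c-T)^\theta$. The exponent without disorder
is $1/8$.

If $q''=\gamma^2q/\sinh^2(\gamma s)$, then
$\gamma^2q/\sinh^2(\gamma s)+\gamma e^{\gamma s}q'/\sinh(\gamma s)$ solves
the differential equation in (\ref{ode}). Taking for $q$ the Legendre
function $Q_{1-\theta}(\coth|\gamma|s)$ gives the form in which Fisher
obtained $\Phi$.

The constants $\mu$ and $c_p$ depend on the model, and we do not compute
them. We do not treat the limit law of $\log\av{\sigma_0\sigma_n}$ in a
typical environment.
\end{remark}

Boundary spins are accessible to exact calculation \cite{Mc,IR}. Regimes of
order and disorder for random quantum Ising models were established in
\cite{CKP,AKN}. A weak disorder limit related to the free energy is analyzed
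in \cite{CGG}, and \cite{CHM} gives determinant formulas for the
magnetization of layered models. The exponent $\theta$ also governs the sign
changes of the localization point of Sinai's diffusion. This was found in
\cite{LMF} and proved by Cheliotis \cite{Ch}. Other parts of the
renormalization picture have been proved for Sinai's walk \cite{BF} and for
the continuum random field Ising chain \cite{CGH}. We know of no earlier
proof that the bulk magnetization or correlation has exponent $\theta$, even
in the logarithmic sense.

We use strong approximation, as do Lawler and Trujillo Ferreras \cite{LT}; see also
\cite{Q}. They use the dyadic approximation of \cite{KMT} to match all
sufficiently large loops of a random walk soup with those of a Poissonian
Brownian soup. Here we apply it to the excursions of the walk
$\sum\log(J_x/h_x)$ below its running maximum. The environments that carry
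the mean are rare, so the matching must remain valid after conditioning on
them. We arrange this by coupling independently on dyadic blocks. Strong
approximation has been used for other rare events of random walks, for
example in \cite{DW}. The Brownian calculation in Section \ref{brown} is a
version of those in \cite{F2,LMF,Ch}. The main new step is the passage from
the walk to the bulk spins.

Section \ref{pot} states two propositions about the spins in a fixed
environment. Sections \ref{brown} and \ref{strong} treat the Brownian
potential and the coupling. The theorems are deduced in Sections
\ref{magsec} and \ref{corrsec}. The two propositions are proved in Section
\ref{fixed}.

\section{The potential and the spins}\label{pot}

The {\em potential} $V$ is defined by $V(0)=0$,
$V(x+1)-V(x)=\log(J_x/h_x)$, and linear interpolation. Its increments are
bounded by $\log(1/\kappa)$.

Let $f$ be continuous on $\R$ with $f(0)=0$. Its largest rise and largest
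drop on $[a,b]$ are
\[ U(a,b)=\max_{a\le x\le y\le b}[f(y)-f(x)],\qquad
   D(a,b)=\max_{a\le x\le y\le b}[f(x)-f(y)]. \]
For $s\ge0$, let
\[ \tau_+(s)=\inf\{x\ge0:D(0,x)\ge s\},\qquad
   M_+(s)=\max_{[0,\tau_+(s)]}f. \]
Thus $M_+(s)$ is the level of the first excursion of depth at least $s$
below the running maximum. Define $\tau_-,M_-$ in the same way from the
function $-f(-x)$, and put
\[ Y(s)=M_+(s)+M_-(s). \]
The function $Y$ is nondecreasing and left continuous. It can only increase
if a nondecreasing function vanishing at $0$ is added to $f$. A superscript
$(n)$ means that the origin has been moved to $n$. When necessary, a
superscript also indicates the function $f$.

We record two elementary facts. Suppose $-\tau_-(s)\le z\le0$, and let
$s'=f(z)-\min_{[z,0]}f$. Then $s'\le s$ and $M_-(s')\le s'-f(z)$. Hence
\begin{equation}\label{cross}
 f(z)\le s',\qquad f(z)\le M_+(s')-[Y(s')-s'].
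\end{equation}
There is a symmetric lower bound for $f$ on $[0,\tau_+(s)]$. Next, if
$|f-g|\le\eta$ on $[0,\tau^g_+(s+2\eta)]$, then
\begin{equation}\label{stable}
 \tau_+^f(s)\le\tau_+^g(s+2\eta),\qquad
 M_+^f(s)\le M_+^g(s+2\eta)+\eta.
\end{equation}

The next two propositions say that the spin at the origin takes part in long
range order essentially when $Y(s)\ge s$ at all relevant scales. In them
$f=V$, the environment is an arbitrary sequence in $[\kappa,1-\kappa]^2$,
and the constants depend only on $\kappa$.

\begin{proposition}\label{upper}
Suppose $m>0$, $L\ge1$, $Y(s)\le s-m$, and $\tau_\pm(s)\le L$. Then
\[ \av{\sigma_0}_H\le CLe^{-m}+CHL^2e^{s+m}. \]
If also $n\ge\tau_+(s)$ or $n\le-\tau_-(s)$, then
$\av{\sigma_0\sigma_n}\le CLe^{-m}$.
\end{proposition}

From now on $m(s)=s^{1/6}$, $k$ is a large power of $2$, and
$\ell=64k^{12}$. We write $e_k$ for any quantity bounded by
$C\exp(-ck^{1/9})$. Let $F$ be the expectation of $\sigma_0$ in the strip
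$|x|\le\ell$ with plus boundary conditions and $H=0$. It is a continuous
function of the environment, and it is bounded below by a positive constant
depending on $k$.

For an integer $\Gamma>k^4$, we call the origin {\em $(k,\Gamma)$-active}
if $M_\pm(k^4)\ge k^2$ and
\[ Y(s)\ge s+4m(s),\quad \tau_\pm(s)\le8s^3
 \qquad\mbox{for all } 2k\le s\le\Gamma. \]

\begin{proposition}\label{lower}
Suppose the origin is $(k,\Gamma)$-active, where $\Gamma$ is sufficiently
large in terms of $k$.
\begin{itemize}
\item[(a)] If $He^\Gamma\ge k$, then $\av{\sigma_0}_H\ge(1-e_k)F$.
\item[(b)] Suppose that for some $d\in[\Gamma^{-2},1]$,
\begin{equation}\label{drift}
 V(x')-V(x)\ge\frac{d(x'-x)}3-\frac{\Gamma+dx}{30},\qquad 0\le x\le x'.
\end{equation}
Then $\av{\sigma_0}\ge(1-e_k)F$.
\item[(c)] If $0<n\le\Gamma^3$, $\Gamma=\lfloor D(0,n)\rfloor$, and $n$ is
also $(k,\Gamma)$-active, then
$\av{\sigma_0\sigma_n}\ge(1-e_k)FF^{(n)}$.
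\end{itemize}
\end{proposition}

\section{The Brownian potential}\label{brown}

Let $B(x)=\sqrt v\,W(x)+v\delta x$, where $W$ is a standard two-sided
Brownian motion. Until Section \ref{fixed}, the quantities
$D,\tau_\pm,M_\pm,Y$ refer to $B$ unless we say otherwise. Constants are
uniform for $\nu$ near $\nu_0$. Put
\[ a(s)=\frac{e^{2\delta s}-1}{2\delta}, \]
with $a(s)=s$ if $\delta=0$.

The variable $M_+(s)$ is exponential with mean $a(s)$ \cite{T}. Let $t>s$.
At time $\tau_+(s)$ the path is at depth $s$ below its maximum. With
probability $a(s)/a(t)$ it reaches depth $t$ before returning to the
maximum. So $M_+(t)-M_+(s)$ is independent of the path up to $\tau_+(s)$. It
is zero with probability $a(s)/a(t)$, and otherwise is exponential with mean
$a(t)$. Consequently $Y$ has independent increments. At scale $t$ it jumps
at rate $2a'(t)/a(t)$, by an exponential amount with mean $a(t)$.

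\begin{lemma}\label{phase}
Let $b$ be nonnegative, nondecreasing, and $C^1$ on $[s,\infty)$. On the
event that $Y\ge b$ on $[s,t]$, the variable $Y(t)-b(t)$ has the
subprobability density
\begin{equation}\label{dens}
 \Big(\frac{p_1(t)}{a(t)}+\frac{p_2(t)\,x}{a(t)^2}\Big)e^{-x/a(t)},
 \qquad x>0,
\end{equation}
where $p_1,p_2\ge0$ and
\begin{equation}\label{system}
 p_1'=\frac{b'}a(p_2-p_1)-\frac{a'}ap_1,\qquad
 p_2'=-\frac{b'}ap_2+\frac{a'}ap_1.
\end{equation}
At $t=s$ we have $(p_1,p_2)=e^{-b/a}(b/a,1)$. For $t>s$, the same holds
conditionally on $Y(u)=b(s)$, where $u\le s$. In that case the initial value
is $(2q(1-q),(1-q)^2)$ with $q=a(u)/a(s)$.
\end{lemma}

\begin{proof}
The initial values follow from the description of $M_\pm$. The process $Y-b$
moves down at speed $b'$, jumps up at a locally bounded rate, and is killed
at $0$. Its density is therefore the unique solution of
\[ \partial_t\rho(x)=b'\,\partial_x\rho(x)+\frac{2a'}a
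 \Big[\int_0^x\rho(y)\,\frac{e^{-(x-y)/a}}a\,dy-\rho(x)\Big]. \]
Substitute (\ref{dens}). The terms in $x^2e^{-x/a}$ cancel, and the other
terms give (\ref{system}). This system preserves nonnegativity.
\end{proof}

For $s\ge1$ and $g\ge0$, define
\[ A^0(s,\Gamma)=\{Y(t)\ge t,\ s\le t\le\Gamma\},\qquad
 A^+(s,\Gamma)=\{Y(t)\ge t+t^{1/5},\ s\le t\le\Gamma\}, \]
\[ A^-_g(s,\Gamma)=\{Y(t)\ge t-t^{1/5}-g,\ s\le t\le\Gamma\},
 \qquad A^-=A^-_0. \]
These events are increasing in the increments of $B$. Put
$\hG=\min\{\Gamma,1/|\delta|\}$. We always assume that $\delta\Gamma$ is
bounded below, and constants may depend on this lower bound.

\begin{lemma}\label{survival}
\mbox{}
\begin{itemize}
\item[(a)] We have $\Prob(A^-_g(s,\Gamma))\le C[(s+g)/\hG]^\theta$. If
$s\le\hG$ and $\Gamma'\ge\Gamma$, then
$\Prob(A^+(s,\Gamma))\ge c(s/\hG)^\theta$ and
\[ \Prob\big(A^-(s,\Gamma)\setminus A^+(s,\Gamma')\big)\le
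 C\Big(s^{-4/5}+\frac{\Gamma'-\Gamma}{\hG}\Big)
 \Big(\frac s\hG\Big)^\theta. \]
\item[(b)] There is a continuous function $\varphi$ such that, as
$\Gamma\to\infty$ and $\delta\Gamma\to\gamma$,
\[ \Gamma^\theta\,\Prob(A^0(s,\Gamma)\mid Y(s)=y)\to
 \varphi(s,y)\,\Phi(\gamma), \]
locally uniformly in $y\ge s$. If $\delta=0$, the corresponding vector
$\Gamma^\theta(p_1,p_2)(\Gamma)$ converges. Moreover $\Phi>0$, and
$\Phi_\infty$ exists in $(0,\infty)$.
\item[(c)] If $\delta=0$ and $s\le t\le\sqrt L$, then
\[ \Prob\big(\tau_+(t)>L,\ A^-_g(s,D(0,L))\big)
 \le C\Big(\frac{s+g}t\Big)^\theta e^{-cL/t^2}. \]
Also $\Prob(A^-_g(s,D(0,L)))\le C[(s+g)/\sqrt L]^\theta$ for all $s\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For each of the three boundaries and $t\le\hG$, the system
(\ref{system}) reads
\[ t\,p'=\big[{\bf Q}+O(|\delta|t+t^{-4/5})\big]p,\qquad
 {\bf Q}=\begin{pmatrix}-2&1\\1&-1\end{pmatrix}. \]
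The symmetric matrix ${\bf Q}$ has largest eigenvalue $-\theta$. Let $\psi$
be the positive eigenvector with $\psi_1+\psi_2=1$. Since $p\ge0$,
\[ t\,[\log(\psi\cdot p)]'=-\theta+O(|\delta|t+t^{-4/5}). \]
The error has bounded integral against $dt/t$. So between two scales
$t_1\le t_2\le\hG$, the mass $p_1+p_2$ is multiplied by a factor comparable
to $(t_1/t_2)^\theta$. On $[\hG,\Gamma]$ it changes by a bounded factor,
because $(p_1+p_2)'=-b'p_1/a$ and $\int_{\hG}^\Gamma dt/a\le C$.

This proves the first two bounds. For $A_g^-$, start at scale $4(s+g)$;
there is nothing to prove if this exceeds $\hG$. For the last bound, the
initial values for the boundaries $t\pm t^{1/5}$ differ by $O(s^{-4/5})$,
and the coefficients differ by $O(t^{-4/5}/a(t))$. Variation of constants
gives the bound for $\Gamma'=\Gamma$. On $[\Gamma,\Gamma']$, mass is lost at
relative rate at most $C/\hG$.

(b) Given $Y(s)=y$, the constraint holds automatically up to scale $y$.
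From there we apply the last part of Lemma \ref{phase} with $b(t)=t$. If
$\delta=0$, then $tp'={\bf Q}p$, and $t^\theta p(t)$ converges to a multiple
$\varphi(s,y)\psi$ of $\psi$. In general, for small $\eta>0$, variation of
constants gives
\[ (\eta\Gamma)^\theta p(\eta\Gamma)=\varphi(s,y)\psi+O(\eta)+o(1). \]
After rescaling by $\Gamma$, the system on $[\eta\Gamma,\Gamma]$ converges
to the system with parameter $\gamma$. Eliminating $p_1$ shows that
$P=p_1+p_2$ satisfies
\[ P''+\frac{2(1+a')}aP'+\frac P{a^2}=0, \]
which is the equation in (\ref{ode}). Every subsequential limit of
$\Gamma^\theta P(\Gamma t)$ is thus a solution whose product with $t^\theta$
tends to $\varphi(s,y)$ as $t\to0$. It must be $\varphi(s,y)P_\gamma$. The
bounds in (a) show that $\Phi>0$. They also show that the decreasing
function $P_1(\gamma)=\gamma^{-\theta}\Phi(\gamma)$ has a positive limit.

(c) Suppose $\tau_+(t)>L$. Among the numbers $u=2^{-j}t\ge s$, $j\ge0$, take
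the smallest with $\tau_+(u)>Lu/t$. There is no drop of size $u$ in
$[Lu/2t,Lu/t]$. This has probability at most $Ce^{-cL/(tu)}$. If $u\ge2s$,
then in addition $\tau_+(u/2)\le Lu/2t$ and $A^-_g(s,u/2)$ holds. These two
conditions together depend only on $B$ to the left of $Lu/2t$. By (a), the
probability for a given $u$ is at most
$C[(s+g)/u]^\theta e^{-cL/(tu)}$. Summing over $u$ gives the first claim.
The second follows from (a) and the first claim with $t=\sqrt L$.
\end{proof}

For $k^4\le\hG$ and $\Gamma'\ge\Gamma$, let
\[ G(\Gamma')=A^+(k,\Gamma')\cap\{M_\pm(k^4/2)\ge2k^2\}. \]
Put $u=k^4/2$. Given $M_\pm(u)$, the event $A^-(u,\Gamma)$ has probability
at most $C[(u+Y(u))/\hG]^\theta$, by (a) and independence of increments. The
variables $M_\pm(u)$ are independent exponentials with mean comparable to
$u$. So the probability that $A^-(k,\Gamma)$ holds and one of them is below
$2k^2$ is at most $Ck^{4\theta-2}\hG^{-\theta}$. Both $4\theta-2$ and
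$\theta-4/5$ are less than $-2/5$. Hence
\begin{equation}\label{bad}
 \Prob\big(A^-(k,\Gamma)\setminus G(\Gamma')\big)\le
 C\Big(k^{-2/5}+k^\theta\,\frac{\Gamma'-\Gamma}\hG\Big)\hG^{-\theta}.
\end{equation}

\section{Strong approximation}\label{strong}

We use the dyadic approximation in the following form. It is the analogue,
for a walk with general bounded steps, of the estimate for bridges in
\cite[Section 6]{LT}. The uniformity of the constants is due to Sakhanenko.

\begin{lemma}[\cite{KMT,Sa}]\label{kmt}
There are $c,C$, depending only on $\kappa$, with the following property.
For every $\nu$ and every integer $L\ge1$, the environment and $B$ can be
coupled on $[0,L]$ so that
\[ \E\exp\Big\{c\max_{[0,L]}|V-B|\Big\}\le CL^C. \]
\end{lemma}

Cut the line at the points $0,\pm1,\pm2,\pm4,\ldots$. On each of the
resulting blocks, couple the environment with the increments of $B$ by Lemma
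\ref{kmt}. Do this independently on different blocks. For $s$ a power of
$2$, let ${\cal F}_s$ be generated by the blocks in $[-s^3,s^3]$. Call $s$
{\em regular} if
\[ \tau_\pm(2s)\le s^3,\qquad \max_{[-s^3,s^3]}|V-B|\le s^{1/8}. \]
This event belongs to ${\cal F}_s$. There are $O(\log s)$ blocks involved.
If $|\delta|s$ is bounded, each interval of length $s^2$ contains a drop of
$2s$ with probability bounded below. Therefore
\begin{equation}\label{irreg}
 \Prob\{s\mbox{ is not regular}\}\le C\exp(-cs^{1/9}).
\end{equation}

By (\ref{stable}), regularity has the following consequences for large $k$.
\begin{itemize}
\item[(R1)] Suppose $s\ge k$ is regular and $Y(t)<t-t^{1/5}$ for some
$t\in[s/2,s]$. Then Proposition \ref{upper} applies to $V$ at scale
$t-2s^{1/8}$, with $m=m(t)$ and $L=s^3$. The times $\tau^V_\pm$ at that
scale are at most $\tau_\pm(t)$.
\item[(R2)] Suppose all powers of $2$ in $[k,4\Gamma]$ are regular and
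$G(\Gamma)$ holds. Then the origin is $(k,\Gamma')$-active for every integer
$\Gamma'$ with $k^4<\Gamma'\le\Gamma+3\Gamma^{1/8}$.
\end{itemize}

The next lemma shows that a failure of the coupling at a small scale remains
unlikely on the rare events that matter.

\begin{lemma}\label{decouple}
If $E\in{\cal F}_s$ and $|\delta|s\le1$, then
\[ \Prob(E\cap A^-(2s,\Gamma))\le Cs\,\Prob(E)^{1/2}\,\hG^{-\theta}. \]
If $\delta=0$ and $s^3\le L/2$, then
$\Prob(E\cap A^-(2s,D(0,L)))\le Cs\,\Prob(E)^{1/2}L^{-\theta/2}$.
\end{lemma}

\begin{proof}
Remove $[-s^3,s^3]$ and join the remaining increments of $B$. This gives a
copy $B'$ of $B$ that is independent of ${\cal F}_s$. Let
$\rho=\max_{[-s^3,s^3]}|B|$. A drop of $B'$ on either half-line is also a
drop of $B$. Hence $Y^B\le Y^{B'}+2\rho$, and in the second case
$D^B(0,L)\ge D^{B'}(0,L/2)$. Condition on ${\cal F}_s$ and apply Lemma
\ref{survival}(a) or (c) with $g=2\rho$. Then use the Cauchy--Schwarz
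inequality and $\E(s+\rho)^{2\theta}\le Cs^{4\theta}\le Cs^2$.
\end{proof}

\section{The magnetization}\label{magsec}

In this section we prove Theorem \ref{mag}. The number $k$ is fixed until
the end of each argument. We specify the coupling on the finitely many
blocks that determine $F$ as follows. Take a fixed coupling of $W$ with an
environment of law $\nu_0$. Then choose the environment of law $\nu$ so that
it converges to this one in probability. Since the steps are bounded, Lemma
\ref{kmt} still holds on these blocks, with $2C$ in place of $C$, once $\nu$
is close enough to $\nu_0$.

\begin{proof}[Proof of Theorem \ref{mag}(a)]
Let $\Gamma=\log(1/H)$ and $\Gamma_\pm=\Gamma\pm\Gamma^{1/2}$. Let $S$ be
the least power of two $s\ge k$ such that $A^-(s,\Gamma_-)$ holds and all
powers of $2$ in $[s,8\Gamma]$ are regular. Conditions over an empty range
are regarded as satisfied.

If $S=s>k$, then $A^-(s,\Gamma_-)$ holds and there are two possibilities.
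The first is that $s/2\le8\Gamma$ is not regular. By (\ref{irreg}) and Lemma
\ref{decouple}, the sum over $s$ of the probabilities of this case is at
most $(e_k+o(1))\hG^{-\theta}$. Here $o(1)$ accounts for the scales above
$1/|\delta|$. The second is that (R1) applies with some $t\le\Gamma_-$. In
that case
\[ \av{\sigma_0}_H\le Cs^3e^{-m(t)}+Cs^6e^{t+m(t)-\Gamma}
 \le C\exp(-cs^{1/6}), \]
and the probability is at most $C(s/\hG)^\theta$. The second case is
incompatible with $A^-(k,\Gamma_-)$. Therefore
\begin{equation}\label{S}
 \E[\av{\sigma_0}_H;\,S>k]+\Prob(A^-(k,\Gamma_-),\,S>k)
 \le(e_k+o(1))\hG^{-\theta}.
\end{equation}

The Griffiths inequalities and continuity in $H$ give
$\av{\sigma_0}_H\le F+o(1)$, uniformly in the environment. On
$\{S=k\}\cap G(\Gamma_+)$, (R2) and Proposition \ref{lower}(a) give
$\av{\sigma_0}_H\ge(1-e_k)F$. We combine these bounds with (\ref{bad}) and
(\ref{S}) to get
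\begin{equation}\label{main}
 \Mag(\nu,H)=\E[F;\,A^0(k,\Gamma)]+[O(k^{-2/5})+o(1)]\,\hG^{-\theta}.
\end{equation}

We claim that
\begin{equation}\label{muk}
 \Gamma^\theta\,\E[F;\,A^0(k,\Gamma)]\to\mu_k\Phi(\gamma)
\end{equation}
for a number $\mu_k$ that does not depend on $\gamma$ or on how $\nu$
approaches $\nu_0$. Take a large $u$. By Lemma \ref{decouple}, we may
restrict to the event that $|B|<u/2$ on the blocks determining $F$. The
resulting error in (\ref{muk}) tends to zero as $u\to\infty$, uniformly. On
this event the times $\tau_\pm(u)$ lie beyond those blocks. By the strong
Markov property, the indicator of $A^0(u,\Gamma)$ may then be replaced by
its conditional probability given $Y(u)$.

The variables $F$, $Y(u)$ and $\inf_{[k,u]}(Y(t)-t)$ converge in probability
to their values for $\nu_0$, by (\ref{stable}). The last of these limits has
no atom, since $Y(k)$ has a density and is independent of the later
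increments. Now (\ref{muk}) follows from Lemma \ref{survival}(b). Uniform
integrability comes from Lemma \ref{survival}(a).

By (\ref{main}) and (\ref{muk}), all limit points of
$\Gamma^\theta\Mag(\nu,H)/\Phi(\gamma)$ are within $O(k^{-2/5})$ of $\mu_k$.
So $\mu_k$ converges to a finite $\mu$, which is the required limit. For one
large fixed $k$, Lemma \ref{survival}(a), (\ref{bad}) and (\ref{S}) show
that $\{S=k\}\cap G(\Gamma_+)$ has probability at least $c\hG^{-\theta}$.
Since $F$ is bounded below, $\mu>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mag}(b)]
For each $K\ge1$ we have $\Mag(\nu,0)\le\Mag(\nu,e^{-K/\delta})$. Applying
(a) and letting $K\to\infty$ gives the upper bound.

For the lower bound, let $\Gamma=\lceil K/\delta\rceil$ and $d=v\delta$.
Then $\hG=1/\delta$. The constants in (\ref{bad}) and the quantity $e_k$ in
(\ref{S}) do not depend on $K$. Let $E_K$ be the increasing event
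\[ B(x')-B(x)\ge\frac{d(x'-x)}2-\frac{K/\delta+dx}{100}
 \qquad\mbox{for all }0\le x\le x'. \]
By scaling, its probability depends only on $K$. It tends to $1$ as
$K\to\infty$, because the largest drop starting in $[0,x]$ of a Brownian
motion with positive drift is almost surely $O(\log x)$. The Harris
inequality gives
\[ \Prob(A^0(k,\Gamma)\setminus E_K)\le C(k\delta)^\theta\,\Prob(E_K^c). \]
By Lemma \ref{kmt}, $|V(x)-B(x)|\le(\Gamma+dx)/100$ for all $x\ge0$, outside
an event of probability $o(\delta^\theta)$. Together with $E_K$, this
implies (\ref{drift}). Using Proposition \ref{lower}(b) in place of
\ref{lower}(a), we obtain
\[ \liminf\delta^{-\theta}\Mag(\nu,0)\ge
 \mu_kK^{-\theta}\Phi(K)-Ck^{-2/5}-Ck^\theta\,\Prob(E_K^c). \]
Let $K\to\infty$ and then $k\to\infty$.
\end{proof}

\section{The correlation function}\label{corrsec}

We now prove Theorem \ref{corr}. Here $\nu$ is fixed and $\delta=0$. Let
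$n'=\lfloor n/2\rfloor$. To the left of $n'$ we use the dyadic blocks
centered at $0$. To the right of $n'$ we use those centered at $n$. Put
\[ D=D(0,n),\qquad D_0=D(0,n'),\qquad D_n=D(n',n). \]
We discard events whose probability decays faster than every power of $n$.
We may therefore assume that $D_0,D_n\ge2n^{1/3}$ and $D\le n$. We may also
assume that all scales $s$ with $s^3>n'/2$ are regular at both points.

\medskip\noindent{\em Reduction to a Brownian event.}
Let $S_0$ be the least power of two $s\ge k$ such that $A^-(s,D_0)$ holds
and all powers of $2$ in $[s,(n'/2)^{1/3}]$ are regular. Put $w_0=1$ if
$S_0=k$, or if $S_0/2$ is at most $(n'/2)^{1/3}$ and is not regular.
Otherwise put $w_0=C\exp(-cS_0^{1/6})$. Define $S_n,w_n$ in the same way at
$n$.

The pairs $(S_0,w_0)$ and $(S_n,w_n)$ are independent. By (R1) and
Proposition \ref{upper},
\[ \av{\sigma_0\sigma_n}^p\le\min\{w_0,w_n\}^p\le w_0^{p/2}w_n^{p/2}. \]
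The proof of (\ref{S}), with Lemma \ref{survival}(c) and the second part of
Lemma \ref{decouple}, gives
\[ \E[w_0^{p/2};\,S_0>k]+\Prob(A^-(k,D_0),\,S_0>k)\le e_kn^{-\theta/2},
 \qquad \E w_0^{p/2}\le Ck^\theta n^{-\theta/2}. \]
So we may impose or remove the condition $S_0=S_n=k$ below at a cost of
$e_kn^{-\theta}$. When this condition holds, we have the following.
\begin{itemize}
\item If $A^-(k,D)$ fails at $0$ or at $n$, it fails at a scale of at least
$n^{1/3}$. By (R1), $\av{\sigma_0\sigma_n}$ is then smaller than any power
of $n$.
\item If $G(D)$ holds at both points, then
$\av{\sigma_0\sigma_n}\ge(1-e_k)FF^{(n)}$. This follows from (R2) and
Proposition \ref{lower}(c), since $|D^V(0,n)-D|\le3D^{1/8}$.
\item In all cases $\av{\sigma_0\sigma_n}\le FF^{(n)}$, by the Griffiths
inequalities.
\end{itemize}

Let $\eta=(\log k)^{-2}$ and $t=\eta\sqrt n$. Let $\chi$ be a continuous
function with values in $[0,1]$, equal to $1$ on $[0,1/5]$ and to $0$ on
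$[1/4,\infty)$. Put
\[ \chi_0=\chi(\tau_+(t)/n),\qquad \chi_n=\chi(\tau^{(n)}_-(t)/n). \]
By Lemma \ref{survival}(c), inserting the factor $\chi_0\chi_n$ costs at
most $Ck^{2\theta}\eta^{-\theta}e^{-c/\eta^2}n^{-\theta}$. With this factor
present, the paths stopped at scale $t$ around $0$ and $n$ use disjoint
half-lines. By (\ref{bad}), exchanging any of $A^-(k,t)$, $A^0(k,t)$, $G(t)$
for another then costs at most $C\eta^{-2\theta}k^{\theta-2/5}n^{-\theta}$.
Since $\theta<2/5$, all these errors are at most $r_kn^{-\theta}$, where
$r_k\to0$.

The events $A^+(k,\sqrt n)$ at $0$ and at $n$, and the event
$\{D\le\sqrt n\}$, are increasing. By the Harris inequality, $A^+(k,D)$
holds at both points with probability at least $ck^{2\theta}n^{-\theta}$.
For one large $k$ this exceeds the errors just listed. Hence
\begin{equation}\label{positive}
 \liminf n^\theta\,\E[\av{\sigma_0\sigma_n}^p]>0.
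\end{equation}

\medskip\noindent{\em The scales above $t$.}
Condition on the two stopped paths. Let
\[ X_0=\frac{Y(t)-t}{\sqrt n},\qquad X_n=\frac{Y^{(n)}(t)-t}{\sqrt n},
 \qquad z=1-\frac{\tau_+(t)+\tau_-^{(n)}(t)}n. \]
Form a reduced path consisting of a descent by $t$, the Brownian piece of
duration $zn$ between the two stopped paths, and another descent by $t$. Its
largest drop is $D$. It also determines the increments of $M_+$ and
$M^{(n)}_-$ on $[t,D]$. The increments of $M_-$ and $M_+^{(n)}$ are
independent of it. So the conditional probability that $A^0(t,D)$ holds at
both points is a function $\Psi(X_0,X_n,z)$. By scaling, $\Psi$ does not
depend on $n$. It is nondecreasing in its first two arguments.

Moreover, $\Psi$ is continuous in $z\in[1/2,1]$, uniformly in the other
arguments. To see this, rescale and fix a small $\zeta>0$. If $z'$ is close
to $z$, Brownian paths of durations $z$ and $z'$ can be coupled so that,
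with probability close to one, they differ only in a middle piece. This
piece has duration about $\zeta$ and the same total increment in both paths.
The quantities above depend only on the values of the reduced path at its
alternating maxima and minima separated by moves of size at least $\eta$
(the $\eta$-extrema of \cite{NP}). Almost surely, the midpoint is not such
an extremum and no two local extrema differ by exactly $\eta$. So these
values agree for the two paths with probability tending to one as $z'\to z$
and then $\zeta\to0$.

The corresponding conditional probabilities for $A^\pm(t,D)$ lie between the
two values $\Psi(X_0\pm n^{-3/10},X_n\pm n^{-3/10},z)$. On $A^0(k,t)$, the
variable $X_0$ has density $O(n^{-\theta/2})$ for fixed $k$, by
(\ref{dens}). The same is true of $X_n$. For fixed $z$, monotonicity shows
that the shift changes the expectation by $o(n^{-\theta})$. By uniform
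continuity we need only consider finitely many $z$. Therefore
\begin{equation}\label{In}
 \limsup_{n\to\infty}\,
 \big|n^\theta\,\E[\av{\sigma_0\sigma_n}^p]-I_n\big|\le Cr_k,
\end{equation}
where
\[ I_n=n^\theta\,\E\big[(FF^{(n)})^p\,\chi_0\chi_n\,\Psi(X_0,X_n,z);\
 A^0(k,t)\mbox{ holds at }0\mbox{ and }n\big]. \]

\medskip\noindent{\em Convergence of $I_n$.}
Fix $k$, and let $t'=\eta'\sqrt n$ with $\eta'<\eta$. The argument for
(\ref{muk}), with the convergence of the vector in Lemma \ref{survival}(b),
shows that the measure
\[ n^{\theta/2}\,\E\big[F^p;\ A^0(k,t'),\ (Y(t')-t')/\sqrt n\in\cdot\,\big]\]
converges in total variation. Given the path stopped at scale $t'$, consider
the indicator of $A^0(t',t)$, the variable $X_0$, and
$[\tau_+(t)-\tau_+(t')]/n$. Their joint law depends only on
$(Y(t')-t')/\sqrt n$, and not on $n$. The same statements hold at $n$.

The quantity $I_n$ is the integral of a bounded function against the product
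of the weighted laws at $0$ and at $n$. It follows that this integral
converges if we replace $\tau_+(t)$ by $\tau_+(t)-\tau_+(t')$, and do the
same at $n$. For every $\alpha>0$ and small $\eta'$, Lemma
\ref{survival}(c) gives
\[ n^{\theta/2}\,\Pr{}\big(A^0(k,t'),\ \tau_+(t')>\alpha n\big)
 \le C(k/\eta')^\theta\exp(-c\alpha/\eta'^2). \]
By the continuity of $\chi$ and $\Psi$, the effect of the replacement tends
to zero with $\eta'$, uniformly in large $n$. So $I_n$ converges. Letting
$k\to\infty$ in (\ref{In}) shows that
$n^\theta\,\E[\av{\sigma_0\sigma_n}^p]$ has a finite limit. The limit is
positive by (\ref{positive}). \qed

\section{The model in a fixed environment}\label{fixed}

\subsection{Introduction}

It remains to prove Propositions \ref{upper} and \ref{lower}. In this
section all path quantities refer to $V$. We take $\epsilon>0$ and work in a
large strip $|x|\le N$ with plus boundary conditions. All constants are
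independent of $\epsilon$ and $N$. So the two propositions pass to the limit
$\epsilon\to0$, and then to the limit $N\to\infty$.

We use the random-cluster representation with $q=2$; see \cite{G}. The facts
needed are the Edwards--Sokal coupling, the FKG inequality, comparison of
boundary conditions, and planar duality. At $H=0$, the plus magnetization is
the wired probability of a connection to the boundary, and
$\av{\sigma_0\sigma_n}$ is the probability that $(0,0)$ and $(n,0)$ are
connected. The following lemma is proved in \S\ref{transfer}.

\begin{lemma}\label{strip}
Let $a\le y\le b$ be integers. Put $L=b-a+1$, $U=U(a,b)$ and $D=D(a,b)$.
\begin{itemize}
\item[(a)] In $[a,b]\times\Z$ with plus boundary conditions,
$\av{\sigma_y}_H$ is at most
\[ CL\exp\Big\{V(b)-\min_{[a,y]}V\Big\}
 +CL\exp\Big\{\max_{[y,b]}V-V(a)\Big\}+CHL^2e^U. \]
\item[(b)] Let $L\ge2$ and $H=0$. Under the free random-cluster measure on
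$[a,b]\times\Z$, the probability that $[a,b]\times[-t,t]$ has no open
vertical crossing is at most
\[ C\epsilon t\,e^{-U}+C\sqrt L\,e^{(D-U)/2}. \]
\end{itemize}
\end{lemma}

The dual model has the same form, with $h^*_{x+1/2}=J_x$ and
$J^*_{x+1/2}=h_{x+1}$. Its potential is $-V+O(1)$. We identify a
half-integer $y$ with the dual vertex $(y,1/2)$. We say that $y$ {\em leaves
$[a,b]$} if its dual cluster reaches a column outside $(a,b)$. By (a) for
the dual model and comparison of boundary conditions, this has probability
at most
\begin{equation}\label{dual}
 C(b-a+1)\Big[\exp\Big\{\max_{[a,y]}V-V(b)\Big\}
 +\exp\Big\{V(a)-\min_{[y,b]}V\Big\}\Big].
\end{equation}
Here and in the lemma we may use real endpoints, since rounding changes $V$
by $O(1)$.

\subsection{Proof of Proposition \ref{upper}}

The function $u-Y(u)$ starts at zero, is left continuous, and has no upward
jumps. So there is a first $u\le s$ at which it equals $m$. Take
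$[a,b]=[-\tau_-(u),\tau_+(u)]$. Then $V(b)=M_+(u)-u$ and
$\min_{[a,0]}V=-M_-(u)$, and similarly on the other side. The first two
exponents in Lemma \ref{strip}(a), with $y=0$, are therefore both equal to
$-m$.

By (\ref{cross}) and the choice of $u$, we have
$-M_-(u)-m\le V\le M_+(u)+m$ on $[a,b]$. Hence $U\le Y(u)+2m\le s+m$. Round
the endpoints inward, so that $n$ lies outside the strip. By the Griffiths
inequalities, both expectations in the proposition increase when all spins
outside the strip are set to plus. Lemma \ref{strip}(a) now gives both
bounds. \qed

\subsection{Proof of Proposition \ref{lower}}

We show that dual circuits around the origin are unlikely. For $s\le\Gamma$,
let $q_+(s)$ be the first $x\ge0$ with $V(x)=M_+(s)$. Let $r_+(s)$ be the
first $x\ge0$ with $V(x)\ge M_+(s)-m(s)$. Define $q_-,r_-$ from $-V(-x)$.
Put $s_1=k^4$, and let $I$ be the segment of dual vertices with
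$-r_-(s_1)\le y\le r_+(s_1)$.

If $-\tau_-(s)\le z\le0$, then (\ref{cross}) and activity give an $s'\le s$
such that
\begin{equation}\label{alt}
 V(z)\le s'<2k,\qquad\mbox{or}\qquad
 s'\ge2k\ \mbox{ and }\ V(z)\le M_+(s')-4m(s').
\end{equation}
Since $M_+(s_1)\ge k^2$, in either case
\begin{equation}\label{small}
 V(z)\le M_+(s_1)-m(k)\qquad\mbox{if }s'\le s_1.
\end{equation}

\medskip\noindent{\em Points of $I$.}
To each $y\in I$ assign the interval $[-q_-(s_1),q_+(s_1)]$. By
(\ref{small}), its mirror image, and the definition of $I$, both exponents
in (\ref{dual}) are at most $-m(k)$. So the probability that some $y\in I$
leaves its interval is at most $e_k$.

\medskip\noindent{\em Points outside $I$.}
For $y>r_+(s_1)$, let $s(y)$ be the least integer $s\in[s_1,\Gamma]$ with
$y\le r_+(s)$. Put $s(y)=\infty$ if there is none. If $s=s(y)$ is finite,
assign to $y$ the interval
\[ [a,b]=[-r_-(s-1),\ q_+(s)]. \]
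Let $Q=\max_{[0,y]}V$. Then $V(b)\ge Q+m(s)$, while $Q\ge M_+(j)-m(j)$ for
every integer $j\in[s_1,s-1]$.

There is no drop larger than $s$ in $[0,b]$. Hence $\min_{[y,b]}V\ge Q-s$,
and
\[ V(a)-\min_{[y,b]}V\le s-Y(s-1)+2m(s-1)\le1-2m(s-1). \]
For the other exponent, apply (\ref{alt}) to $z\in[a,0]$, with $s'\le s-1$.
If $s'\ge s_1$, then
$V(z)\le Q+m(\lceil s'\rceil)-4m(s')\le Q$. Otherwise (\ref{small}) gives
$V(z)\le Q+m(s_1)-m(k)$. Thus
\[ V(b)-\max_{[a,y]}V\ge m(s)-m(s_1)+m(k)\ge cs^{1/24}. \]

Make the symmetric definitions for $x<-r_-(s_1)$. For each $s$ there are
$O(s^3)$ points, and their intervals have length $O(s^3)$. Let ${\cal E}$ be
the event that no point, inside or outside $I$, leaves its assigned
interval. By (\ref{dual}), the probability of ${\cal E}^c$ is at most
\[ e_k+C\sum_{s>k^4}s^6\exp(-cs^{1/24})\le e_k. \]

On ${\cal E}$, the dual clusters meeting $I$ are finite and stay away from
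the sides of the strip $|x|\le\ell$. So this strip contains an open circuit
around $I$. Any dual circuit around $I$ passes through dual vertices $x$ and
$y$ to the left and right of $I$. Suppose that $s(y)\le s(x)$ and
$s(y)<\infty$. Then $x<-r_-(s(y)-1)$, so $y$ leaves its interval. The same
argument applies with the roles reversed. Therefore, on ${\cal E}$, all such
vertices satisfy
\begin{equation}\label{far}
 x<-r_-(\Gamma),\qquad y>r_+(\Gamma).
\end{equation}

Condition on the outermost open circuit around $I$ in
$[-\ell,\ell]\times[-R,R]$ and on the edges outside it. The boundary
condition inside is wired. So the origin is joined to the circuit with
conditional probability at least $F$. For circuits around $0$ and $n$ in
disjoint boxes, the corresponding bound is $FF^{(n)}$. We let $R\to\infty$.
It remains to study the clusters of these circuits.

\medskip\noindent{\em Proof of (a).}
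Let $[a,b]=[-r_-(\Gamma),r_+(\Gamma)]$. Activity gives
$U(a,b)\ge\Gamma+2m(\Gamma)$. We claim that $D(a,b)\le\Gamma+2k$. Only drops
from $z<0$ to $w>0$ need checking. Put $s'=V(z)-\min_{[z,0]}V$ and
$s''=\max_{[0,w]}V-V(w)$. By symmetry we may assume $s'\le s''$. Then
(\ref{alt}) gives
\[ V(z)\le M_+(s'')+2k\le s''+V(w)+2k, \]
and $s''\le\Gamma$. This proves the claim.

Apply Lemma \ref{strip}(b) with $t=\lceil e^\Gamma/\epsilon\rceil$. For
large $\Gamma$, the rectangle $[a,b]\times[-t,t]$ has an open vertical
crossing with probability at least $1-e_k$. On this event and ${\cal E}$,
(\ref{far}) shows that no dual circuit around $I$ stays between heights $-t$
and $t$. So, with probability at least $(1-e_k)F$, the cluster ${\cal C}$ of
the origin has at least $t/2$ vertices. Here the wired cluster counts as
infinite.

In a field, the weight of a finite cluster ${\cal C}'$ is multiplied by
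$\cosh(\epsilon H|{\cal C}'|)$. In finite volume, that of the wired cluster
is multiplied by the corresponding exponential. The total factor is
increasing, so the new measure dominates the one at $H=0$. The magnetization
$\av{\sigma_0}_H$ is the mean of $\tanh(\epsilon H|{\cal C}|)$ under the new
measure. It is therefore at least $(1-e_k)F\tanh(k/2)$.

\medskip\noindent{\em Proof of (b).}
Let $L=\Gamma/d$. By (\ref{drift}), $D(0,10L)<\Gamma$ and
$V(10L)\ge\max_{[0,L]}V+2\Gamma$. Hence $r_+(\Gamma)\ge L$. For $y\ge L$ and
the interval $[0,2y]$, both exponents in (\ref{dual}) are at most $-dy/4$.
The sum of these bounds over $y\ge L$ is at most $C\Gamma^5e^{-\Gamma/4}$.
By (\ref{far}), with probability at least $1-e_k$ the event ${\cal E}$ holds
and there is no dual circuit around $I$. The open circuit is then connected
to the boundary.

\medskip\noindent{\em Proof of (c).}
Write $m=m(\Gamma)$. Call $y$ a {\em middle point} if
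$r_+(\Gamma)<y<n-r_-^{(n)}(\Gamma)$. Assign to it the interval
$[a,b]=[-r_-(\Gamma),\,n+r_+^{(n)}(\Gamma)]$. Put $Q=\max_{[0,y]}V$ and
$Q'=\min_{[y,n]}V$. Then
\[ Q\ge M_+(\Gamma)-m,\qquad Q'\le V(n)-M_-^{(n)}(\Gamma)+m,\qquad
 Q-Q'\le\Gamma+1. \]
It follows that $V(b)\ge Q'+Y^{(n)}(\Gamma)-2m\ge Q+2m-1$. By (\ref{alt}),
$\max_{[a,y]}V\le Q+m$. So the first exponent in (\ref{dual}) is at most
$1-m$. By symmetry, so is the second. Since $n\le\Gamma^3$, with probability
at least $1-e_k$ the events ${\cal E}$ and ${\cal E}^{(n)}$ hold and no
middle point leaves its interval.

Suppose that on this event the two open circuits are not connected. Then a
dual circuit surrounds exactly one of them, say the one at $0$. It passes
through a vertex $x$ to the left of $I$, and through a vertex $y<n$ to the
right of $I$. These satisfy (\ref{far}). If $y$ is a middle point, it leaves
its interval. Otherwise $y\ge n-r_-^{(n)}(\Gamma)$, and $y$ has an interval
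assigned from $n$. The left endpoint of that interval is at least
$n-\tau_-^{(n)}(\Gamma)$, which is nonnegative because $\Gamma\le D(0,n)$.
Since $x<0$, again $y$ leaves its interval. This contradiction shows that
the circuits are connected. \qed

\subsection{The transfer matrix}\label{transfer}

We finish by proving Lemma \ref{strip}. Consider the strip $[a,b]\times\Z$
with free boundary conditions and $H=0$. Let $\iota_x$ be the operator that
flips the spin $\sigma_x$ of a row. Put $g_x=\tanh^{-1}(\epsilon h_x)$. Put
$j_x=\tanh^{-1}(\epsilon J_x)$ for $a\le x<b$, and $j_{a-1}=j_b=0$. The
transfer matrix ${\cal T}$ is proportional to
\[ \exp\Big\{\tfrac12\sum j_x\sigma_x\sigma_{x+1}\Big\}\,
 \exp\Big\{\sum g_x\iota_x\Big\}\,
 \exp\Big\{\tfrac12\sum j_x\sigma_x\sigma_{x+1}\Big\}. \]
Normalize it so that its positive unit eigenvector $\Omega$ has eigenvalue
$1$. We use the Jordan--Wigner operators
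\[ \alpha_x=\sigma_x\,\iota_x\iota_{x+1}\cdots\iota_b,\qquad
 \beta_x=\sigma_x\,\iota_{x+1}\cdots\iota_b. \]
They anticommute, and $\beta_b=\sigma_b$. Their only nonzero commutators
with the terms in the exponents are
\[ [\iota_x,\alpha_x]=-2\beta_x,\qquad[\iota_x,\beta_x]=-2\alpha_x, \]
\[ [\sigma_x\sigma_{x+1},\beta_x]=2\alpha_{x+1},\qquad
 [\sigma_x\sigma_{x+1},\alpha_{x+1}]=2\beta_x. \]

Regard the $\alpha_x,\beta_x$ as an orthonormal basis of their span. Define
symmetric maps ${\bf g},{\bf j}$ by
\[ {\bf g}\alpha_x=g_x\beta_x,\quad{\bf g}\beta_x=g_x\alpha_x,\quad
 {\bf j}\beta_x=j_x\alpha_{x+1},\quad{\bf j}\alpha_{x+1}=j_x\beta_x. \]
Let ${\bf G}=e^{\bf j}e^{-\bf g}$ and
${\bf G}'=e^{-\bf j}e^{\bf g}=({\bf G}^T)^{-1}$. Conjugation by ${\cal T}$
acts on the span as ${\bf R}={\bf G}{\bf G}^T$. Put
\[ {\bf D}_-=\tfrac12({\bf G}'-{\bf G})
 =\cosh{\bf j}\,\sinh{\bf g}-\sinh{\bf j}\,\cosh{\bf g}, \]
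\[ {\bf D}_+=\tfrac12({\bf G}'+{\bf G})
 =\cosh{\bf j}\,\cosh{\bf g}-\sinh{\bf j}\,\sinh{\bf g}. \]
Then ${\bf D}_+\alpha_x$ is a combination of $\alpha_x$ and $\alpha_{x+1}$
with bounded coefficients. Also
\[ {\bf D}_-\alpha_x=\epsilon\cosh g_x\,
 \big(h_x\cosh j_x\,\beta_x-J_{x-1}\cosh j_{x-1}\,\beta_{x-1}\big). \]
Let $\Lambda$ denote this bidiagonal map from the span of the $\alpha_x$ to
the span of the $\beta_x$. Solving the recursion gives
\begin{equation}\label{inverse}
 \Lambda^{-1}\beta_y=\frac1{\epsilon h_y\cosh j_y}
 \sum_{x=a}^y\frac{e^{V(y)-V(x)}}{\cosh g_x}\,\alpha_x.
\end{equation}

\medskip\noindent{\em The spectrum.}
We use the standard diagonalization of the Ising transfer matrix
\cite{K,SML}. The eigenvalues of ${\bf R}$ are $e^{\pm\lambda_i}$, with
$0<\lambda_1\le\cdots\le\lambda_L$. The eigenvalues of ${\cal T}$ are
$\exp(-\sum_{i\in S}\lambda_i)$ for $S\subset\{1,\ldots,L\}$. The
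corresponding eigenvector is even or odd under the global spin flip
according to the parity of $|S|$.

We have $4{\bf D}_-{\bf D}_-^T={\bf R}+{\bf R}^{-1}-2$. Changing the signs
of all the $\beta_x$ turns ${\bf R}$ into ${\bf R}^{-1}$. It follows that
the singular values of $\Lambda$ are $\sinh(\lambda_i/2)$. They are bounded,
so they are comparable to the $\lambda_i$.

By (\ref{inverse}), $ce^U\le\epsilon\|\Lambda^{-1}\|\le CLe^U$. Now delete
the column $\alpha_a$ and the row $\beta_b$ of $\Lambda$. The result is
bidiagonal with the roles of $J$ and $h$ exchanged. The entries of its
inverse are at most $C\epsilon^{-1}e^D$ in absolute value. By interlacing of
singular values,
\begin{equation}\label{gaps}
 \frac{c\epsilon}L\,e^{-U}\le\lambda_1\le C\epsilon e^{-U},\qquad
 \lambda_2\ge\frac{c\epsilon}L\,e^{-D}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{strip}(a)]
Let
\[ Z=(1+{\bf R})(1-{\bf R})^{-1}\beta_b={\bf D}_+\Lambda^{-1}\beta_b. \]
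By (\ref{inverse}), $Z=\sum z_x\alpha_x$ with
$|z_x|\le C\epsilon^{-1}e^{V(b)-V(x)}$. Since ${\cal T}\Omega=\Omega$, we
have $(1-{\cal T})Z\Omega=(1+{\cal T})\sigma_b\Omega$. The vectors $Z\Omega$
and $\sigma_b\Omega$ are odd, so
$Z\Omega=\sum_{t\in\Z}{\cal T}^{|t|}\sigma_b\Omega$.

For $x>y$ the real matrix $\sigma_y\alpha_x$ is antisymmetric, and its
expectation in $\Omega$ vanishes. For $x\le y$ it has norm one. Therefore
\begin{equation}\label{ward}
 \sum_{t\in\Z}\av{\sigma_{(y,0)}\sigma_{(b,t)}}^{\rm free}
 =(\Omega,\sigma_yZ\Omega)\le\frac C\epsilon\sum_{x=a}^ye^{V(b)-V(x)}.
\end{equation}
Reflecting the strip replaces the potential by $-V(-x)+O(1)$. So the
corresponding sum for column $a$ is at most
$C\epsilon^{-1}\sum_{x=y}^be^{V(x)-V(a)}$. Also
$\av{\sigma_{(y,0)}\sigma_{(x,t)}}^{\rm free}\le e^{-\lambda_1|t|}$. By
(\ref{gaps}), the sum of these correlations over the whole strip is at most
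$C\epsilon^{-1}L^2e^U$.

Plus boundary conditions amount to a field of at most $C\epsilon$ on columns
$a$ and $b$. By the GHS inequality \cite{GHS}, the magnetization is concave
along rays of nonnegative fields. Hence the magnetization at $(y,0)$ in
fields $H_u\ge0$ is at most
$\sum_uH_u\av{\sigma_{(y,0)}\sigma_u}^{\rm free}$. The three bounds above
give (a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{strip}(b)]
The rows $\omega_t$ form a reversible Markov chain with stationary law
$\Omega^2$ and the same eigenvalues as ${\cal T}$. Let $f$ be an odd
eigenfunction with eigenvalue $e^{-\lambda_1}$ and $\|f\|_2=1$. The function
$|f|$ is even, and its Dirichlet form is at most that of $f$. The spectral
gap on even functions is at least $1-e^{-\lambda_2}$. Hence, with
$\bar f={\rm sgn}\,f$,
\[ \|f-\bar f\|_2^2\le2\,\Var|f|\le
 2\,\frac{1-e^{-\lambda_1}}{1-e^{-\lambda_2}}
 \le C\,\frac{\lambda_1}{\lambda_2}. \]
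So the mean of $\bar f(\omega_{-t})\bar f(\omega_t)$ is at least
$1-2t\lambda_1-C\sqrt{\lambda_1/\lambda_2}$.

Condition on the open edges. If rows $-t$ and $t$ are not connected, then
flipping all clusters that meet row $t$ changes the sign of this product.
Its conditional mean is then zero. Thus its mean is at most the probability
of a vertical crossing, and (\ref{gaps}) gives (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKN} M. Aizenman, A. Klein, and C. Newman, Percolation methods for
disordered quantum Ising models, in {\em Phase Transitions: Mathematics,
Physics, Biology}, World Scientific, 1993.

\bibitem{BF} A. Bovier and A. Faggionato, Spectral analysis of Sinai's walk
for small eigenvalues, {\em Ann. Probab.} {\bf 36} (2008).

\bibitem{CKP} M. Campanino, A. Klein, and J. F. Perez, Localization in the
ground state of the Ising model with a random transverse field, {\em Comm.
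Math. Phys.} {\bf 135} (1991).

\bibitem{Ch} D. Cheliotis, Diffusion in random environment and the renewal
theorem, {\em Ann. Probab.} {\bf 33} (2005).

\bibitem{CHM} D. Chelkak, C. Hongler, and R. Mahfouf, Magnetization in the
zig-zag layered Ising model and orthogonal polynomials, {\em Ann. Inst.
Fourier} {\bf 74} (2024).

\bibitem{CGH} O. Collin, G. Giacomin, and Y. Hu, Infinite disorder
renormalization fixed point for the continuum random field Ising chain,
{\em Probab. Theory Related Fields} {\bf 190} (2024).

\bibitem{CGG} F. Comets, G. Giacomin, and R. L. Greenblatt, Continuum limit
of random matrix products in statistical mechanics of disordered systems,
{\em Comm. Math. Phys.} {\bf 369} (2019).

\bibitem{DW} D. Denisov and V. Wachtel, Random walks in cones, {\em Ann.
Probab.} {\bf 43} (2015).

\bibitem{F1} D. S. Fisher, Random transverse field Ising spin chains,
{\em Phys. Rev. Lett.} {\bf 69} (1992).

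\bibitem{F2} D. S. Fisher, Critical behavior of random transverse-field
Ising spin chains, {\em Phys. Rev. B} {\bf 51} (1995).

\bibitem{GHS} R. B. Griffiths, C. A. Hurst, and S. Sherman, Concavity of
magnetization of an Ising ferromagnet in a positive external field,
{\em J. Math. Phys.} {\bf 11} (1970).

\bibitem{G} G. Grimmett, {\em The Random-Cluster Model}, Springer, 2006.

\bibitem{IR} F. Igl\'oi and H. Rieger, Random transverse Ising spin chain
and random walks, {\em Phys. Rev. B} {\bf 57} (1998).

\bibitem{K} B. Kaufman, Crystal statistics II. Partition function evaluated
by spinor analysis, {\em Phys. Rev.} {\bf 76} (1949).

\bibitem{KMT} J. Koml\'os, P. Major, and G. Tusn\'ady, An approximation of
partial sums of independent RV's and the sample DF, I and II, {\em Z.
Wahrsch. Verw. Gebiete} {\bf 32} (1975) and {\bf 34} (1976).

\bibitem{LT} G. F. Lawler and J. A. Trujillo Ferreras, Random walk loop
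soup, {\em Trans. Amer. Math. Soc.} {\bf 359} (2007).

\bibitem{LMF} P. Le Doussal, C. Monthus, and D. S. Fisher, Random walkers in
one-dimensional random environments: exact renormalization group analysis,
{\em Phys. Rev. E} {\bf 59} (1999).

\bibitem{Mc} B. M. McCoy, Theory of a two-dimensional Ising model with
random impurities III. Boundary effects, {\em Phys. Rev.} {\bf 188} (1969).

\bibitem{MW} B. M. McCoy and T. T. Wu, Theory of a two-dimensional Ising
model with random impurities I. Thermodynamics, {\em Phys. Rev.} {\bf 176}
(1968).

\bibitem{NP} J. Neveu and J. Pitman, Renewal property of the extrema and
tree property of the excursion of a one-dimensional Brownian motion,
{\em S\'eminaire de Probabilit\'es XXIII}, Springer, 1989.

\bibitem{Q} W. Qian, Coupling Brownian loop soups and random walk loop soups
at all polynomial scales, arXiv:2601.02992.

\bibitem{Sa} A. I. Sakhanenko, Rate of convergence in the invariance
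principle for variables with exponential moments that are not identically
distributed, {\em Trudy Inst. Mat. (Novosibirsk)} {\bf 3} (1984).

\bibitem{SML} T. D. Schultz, D. C. Mattis, and E. H. Lieb, Two-dimensional
Ising model as a soluble problem of many fermions, {\em Rev. Mod. Phys.}
{\bf 36} (1964).

\bibitem{T} H. M. Taylor, A stopped Brownian motion formula, {\em Ann.
Probab.} {\bf 3} (1975).

\end{thebibliography}

\end{document}
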